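\documentclass[10pt,journal,onecolumn,a4paper]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite,enumerate,url}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Zk}{\mathbb{Z}_{k}}
\newcommand{\Ft}{\mathbb{F}_{2}}
\newcommand{\KL}[2]{D\!\left(#1\,\middle\Vert\,#2\right)}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\ICe}{\mathrm{IC}^{\mathrm{ext}}}
\newcommand{\Ii}{I^{\mathrm{int}}}
\newcommand{\Ie}{I^{\mathrm{ext}}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\def\thesubsection{\thesection.\arabic{subsection}}
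\def\thesubsectiondis{\thesectiondis\arabic{subsection}.}
\title{The Gap Between the Prior-Free\\ Internal and External Information}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every integer \(k\geq3\), a total Boolean function is constructed whose prior-free internal information complexity is \(O(\ln k)\) and whose external information complexity is \(\Omega(\sqrt{k})\), for every constant error probability in \((0,1/2)\).
An exponential gap is the largest possible.
The known bounded-error separation for Boolean functions concerns one particular input distribution, and it rests on a method that cannot give a prior-free separation.
Here the upper bound is attained by a single protocol for all input distributions.
The lower bound is derived from the order in which certain posterior probabilities cross their thresholds during the execution of a protocol.
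As a consequence, the direct sum property is shown to fail exponentially for the prior-free external information complexity.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:introduction}
Two parties who evaluate a function by exchanging messages disclose information about their inputs, both to each other and to anyone who overhears them.
Let \(P_{xy}\) be the distribution of the transcript \(\Pi\) when Alice holds \(x\) and Bob holds \(y\), and let \(\mu\) be a prior on \((x,y)\).
The two disclosures are measured by the external and the internal information cost.
Each of these is the value of a minimization over reference distributions for the transcript:
\begin{align}
\label{eq:ext}
\Ie_{\mu}&=I(x,y;\Pi)=\min\nolimits_{Q}\E_{\mu}\left[\KL{P_{xy}}{Q}\right],
\\
\label{eq:int}
\Ii_{\mu}&=I(x;\Pi|y)+I(y;\Pi|x)=\min\nolimits_{(Q_{y}),(Q'_{x})}\E_{\mu}\left[\KL{P_{xy}}{Q_{y}}+\KL{P_{xy}}{Q'_{x}}\right].
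\end{align}
An observer has to predict the transcript with a single distribution, whereas each party may adapt the prediction to its own input.
One always has \(\Ii_{\mu}\leq\Ie_{\mu}\), with equality for product priors \cite{bbcr13}.
The external cost goes back to \cite{cswy01}, and the internal cost to \cite{bjks04,bbcr13}.

Braverman \cite{braverman15} removed the dependence on the prior by maximizing over it, in the way one passes from the mutual information to the capacity of a channel.
For a function \(f\) and an error probability \(\varepsilon\), this leads to the prior-free information complexities
\begin{align}
\label{eq:priorfree}
\IC(f,\varepsilon)&=\inf\max\nolimits_{\mu}\Ii_{\mu},
&
\ICe(f,\varepsilon)&=\inf\max\nolimits_{\mu}\Ie_{\mu}.
\end{align}
The infima are over the protocols that err with probability at most \(\varepsilon\) on every input, and the maxima are over all priors.
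The first quantity is the amortized worst-case communication complexity of \(f\) when \(\varepsilon>0\), see \cite{braverman15}.
The second is the least disclosure to an eavesdropper that can be guaranteed without knowing the prior.

How far apart can these two quantities be?
For \(\varepsilon=0\) the equality function separates them \cite{braverman15}, but that gap disappears as soon as a constant error probability is allowed.
For constant error, Braverman and Minzer \cite{bm21} proved an exponential separation \emph{under a particular prior}.
Their proof shows that the relative discrepancy of Ganor, Kol, and Raz \cite{gkr16} bounds the external information from below.
However, Fontes et al.\ \cite{fontes16} had shown that the relative discrepancy also bounds the \emph{prior-free internal} information complexity from below.
Thus neither the example nor the method of \cite{bm21} separates the quantities in \eqref{eq:priorfree}.
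To the best of our knowledge, it has been open whether they are within a constant factor of each other for Boolean functions and constant error.

We show that they can be exponentially far apart.
For each integer \(k\geq3\) we define a total Boolean function \(f_{k}\) satisfying
\begin{align}
\label{eq:main}
\IC(f_{k},\varepsilon)&\leq22\ln k+14\ln\tfrac{1}{\varepsilon}+23,
&
\ICe(f_{k},\varepsilon)&\geq\tfrac{1-2\varepsilon}{13}\sqrt{k}-1
&
&\forall\varepsilon\in(0,1/2).
\end{align}
The bounded-error communication complexity of any Boolean function is at most exponential in \(\IC(f,1/3)+1\) by \cite{braverman15}, and the external information never exceeds the communication.
Hence the gap in \eqref{eq:main} is optimal up to the constant in the exponent.

The notation and the model are fixed in \S\ref{sec:notation} and \S\ref{sec:model}.
In \S\ref{sec:contributions} we go through the components of the proof and say which of them have precedents.

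\subsection{Notational Conventions}\label{sec:notation}
All probability spaces are finite, and information is measured in nats.
We write \(H\), \(I\), \(D\), and \(\TV\) for the entropy, the mutual information, the Kullback--Leibler divergence, and the total variation distance.
The last is normalized to lie in \([0,1]\), so Pinsker's inequality reads \(\TV\leq\sqrt{D/2}\).
A random variable and its value are denoted by the same letter when no confusion can arise.
The first time at which a condition holds is \(\infty\) if the condition never holds.

We let \([m]=\{1,\ldots,m\}\) and \(r_{+}=\max\{r,0\}\).
The integers modulo \(k\) are denoted by \(\Zk\) and the binary field by \(\Ft\).
For two matrices over \(\Ft\) of the same size, \(\langle M,M'\rangle\) is the sum of the products of the corresponding entries.

\subsection{Protocol Model}\label{sec:model}
A \emph{protocol} is a finite rooted tree in which each internal node is owned by Alice or by Bob and each leaf carries an output bit.
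At a node \(v\), the owner selects a child at random with probabilities that depend only on \(v\) and on the owner's input.
A public coin is a node at which these probabilities do not depend on the input, so public coins are part of the transcript.\footnote{The lower bound in \eqref{eq:main} extends to the usual variants of the model.
A protocol that halts only almost surely can be cut at a large depth; this does not increase the external cost, and it changes the error by an arbitrarily small amount.
Public coins with an infinite range can be replaced by finite ones, by applying Carath\'{e}odory's theorem to the vector formed by the acceptance probabilities and the external cost.
If only one party learns the output, announcing it costs at most \(\ln2\).}
After adding nodes with a single child, we may assume that all leaves have the same depth \(T\).
We denote the node visited at time \(t\) by \(\Pi_{t}\), so that \(\Pi=\Pi_{T}\).

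A protocol is \emph{positive} if all of its transition probabilities are positive for all inputs.
Given a positive protocol and a prior, let \(q(v)\) be the probability that the node \(v\) is visited.
For a child \(w\) of \(v\), let \(q(w|v)=q(w)/q(v)\).
Consider the edges on the path from the root to \(v\), and divide the transition probability of each edge by the corresponding value of \(q(\cdot|\cdot)\).
Let \(A_{v}(x)\) be the product of these ratios over Alice's edges, and let \(B_{v}(y)\) be the product over Bob's edges.
The probability of visiting \(v\) on the input \((x,y)\) is then
\begin{align}
\label{eq:factor}
P_{xy}(v)&=q(v)A_{v}(x)B_{v}(y).
\end{align}
We abbreviate \(A_{\Pi_{t}}(x)\) and \(B_{\Pi_{t}}(y)\) as \(A_{t}\) and \(B_{t}\).

\subsection{Previous Work and Main Contributions}\label{sec:contributions}
\begin{enumerate}[{\bf I.}]
\item
Theorems \ref{thm:upper} and \ref{thm:lower} establish \eqref{eq:main}.
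The closest earlier results are the following.
\begin{itemize}
\item Ganor, Kol, and Raz \cite{gkr16} separated the internal information from the communication exponentially, for a partial Boolean function under a particular prior.
Rao and Sinha \cite{rs18} gave a simpler example and a simpler proof.
\item Ben-Sasson and Maor \cite{bsm15} showed that, for protocols that must publish their output, the external information can be exponentially larger than the sum of the internal information and the information contained in the output.
\item Braverman and Minzer \cite{bm21} separated the internal from the external information exponentially, for the function and the prior of \cite{gkr16}.
\item Ganor, Kol, and Raz \cite{gkr16ext} gave a search problem with small \emph{external} information under every prior and exponentially larger communication.
Both quantities in \eqref{eq:priorfree} are small for that problem.
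\end{itemize}
In \eqref{eq:main} the function is total, the upper bound holds for all priors at once, and the lower bound holds for every error probability bounded away from \(1/2\).

\item
The function \(f_{k}\) is built on a tree with one hidden level at which the two inputs disagree, and it is evaluated by a noisy walk down the tree.
Both ideas come from \cite{gkr16,rs18}.
In those works the inputs also disagree on large parts of the tree below the hidden level.
We let them disagree at the hidden level only.
The parties can then screen out the inputs on which the walk would be expensive.
The screening combines the random bucketing used for the Hamming distance problem \cite{hszz06} with an equality test that stops at the first mismatch, as in \cite{braverman15}.

\item
The main technical contribution is Lemma \ref{lem:leaf}.
It states that a party cannot find a leaf that is consistent with both inputs at the hidden level, unless the external information is large.
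The standard rectangle bounds are of no use here, because they apply to the internal information as well \cite{kllrx15,fontes16}.
Our proof uses the order of the messages.
Following the ratios \(A_{t}\) and \(B_{t}\) along the execution is also the starting point of \cite{bm21}.
The way we use their fluctuations, to show that a party commits to a guess before it can learn whether the guess is right, appears to be new.
Lemma \ref{lem:distance} then passes from leaves to transcripts through a Shearer-type estimate in the spirit of \cite{rs18}.

\item
The function is made total with a cheat sheet \cite{abk16,anshu16}.
The cells of the cheat sheet hold additively shared certificates that are checked by linear queries.
This combination was used by Gavinsky \cite{gavinsky26} and by Wang and Wu \cite{wangwu26}, building on the fully linear proofs of \cite{boneh19}.
Since the input length is of no concern to us, we use a plain rank-one matrix as the certificate, together with a bilinear test of the kind found in \cite{almss98}.

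\item
Corollary \ref{cor:directsum} shows that the prior-free external information complexity has no direct sum property.
The corresponding fact for a fixed prior was obtained in \cite{bm21}.
\end{enumerate}

\section{Preliminaries}\label{sec:preliminaries}
This section collects the general tools.
The first is used for the upper bound, and the others for the lower bound.
Lemmas \ref{lem:ratio}, \ref{lem:posterior}, and \ref{lem:crossing} are proved in Appendix \ref{app:preliminaries}.

\subsection{The Information Radius}
The capacity of a channel equals the smallest radius of a divergence ball that contains all of its output distributions \cite{kemperman74}.
We need only the easy direction of this fact, in a conditional form that is immediate from \eqref{eq:int}.
\begin{lemma}\label{lem:radius}
For any protocol and any families \((Q_{y})\) and \((Q'_{x})\) of distributions on the transcripts,
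\begin{align}
\notag
\max\nolimits_{\mu}\Ii_{\mu}&\leq\max\nolimits_{x,y}\left[\KL{P_{xy}}{Q_{y}}+\KL{P_{xy}}{Q'_{x}}\right].
\end{align}
\end{lemma}

\subsection{Ratio Processes and Their Ticks}
\begin{definition}\label{def:ratio}
A positive adapted process \((R_{t})_{t=0}^{T}\) with \(R_{0}=1\) is a \emph{ratio process of cost at most \(I\)} if \((1/R_{t})\) is a martingale and \(\E[\ln R_{T}]\leq I\).
Let \(\rho_{0}=0\), and let \(\rho_{r+1}\) be the first \(t>\rho_{r}\) with \(R_{t}/R_{\rho_{r}}\notin(1/2,2)\).
The finite ones among \(\rho_{1},\rho_{2},\ldots\) are the \emph{ticks} of the process.
\end{definition}
A protocol with a small information cost can be arbitrarily long.
Counting ticks gives a measure of time that does not depend on the length.
\begin{lemma}\label{lem:ratio}
Let \((R_{t})\) be a ratio process of cost at most \(I\), and let \(k\) be a positive number.
\begin{enumerate}[(a)]
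\item The expected number of ticks is at most \(6I\).
\item \(\PP[\exists t:|\ln R_{t}|\geq k+1]\leq I/k\).
\item \(\PP[\exists s<t:R_{s}>kR_{t}]\leq(12I+2)/k\).
\end{enumerate}
\end{lemma}

\subsection{Posterior Probabilities and Their Crossings}\label{sec:posterior}
In this subsection a positive protocol is run on \((x,y)\sim\mu\), and \(I=\Ie_{\mu}\).
We are also given a random variable \(\Omega\), generated together with the inputs before the execution, such that \(x\) and \(y\) are conditionally independent given \(\Omega\).
We define
\begin{align}
\notag
\cF_{t}&=\sigma(\Omega,\Pi_{t}),
&
\cG_{t}&=\sigma(\Omega,x,y,\Pi_{t}),
&
N_{t}&=\sum\nolimits_{x'}\PP[x=x'|\Omega]\,A_{\Pi_{t}}(x').
\end{align}
\begin{lemma}\label{lem:posterior}~
\begin{enumerate}[(a)]
\item The inputs \(x\) and \(y\) are conditionally independent given \(\cF_{t}\), and
\begin{align}
\label{eq:posterior}
\PP[x=x'|\cF_{t}]&=\PP[x=x'|\Omega]\,A_{\Pi_{t}}(x')/N_{t}.
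\end{align}
The posterior of \(x\) changes only at Alice's steps, and that of \(y\) only at Bob's steps.
\item \((A_{t})\) and \((B_{t})\) are ratio processes of cost at most \(I\) for the filtration \((\cG_{t})\), and \((N_{t})\) is one for \((\cF_{t})\).
\end{enumerate}
\end{lemma}
Since the time is discrete and bounded, part (a) also holds at every stopping time of \((\cF_{t})\) on the event that it is finite.
The next lemma limits the number of coordinates of the input whose posterior can move away from the uniform distribution.
\begin{lemma}\label{lem:crossing}
Let \((\xi_{r})\) be a family of functions of \((\Omega,x,y)\), whose index set may depend on \(\Omega\).
Suppose that, given \(\Omega\), the \(\xi_{r}\) are independent and uniform on a set with \(h\) elements.
Let \(p_{t}(r,c)=\PP[\xi_{r}=c|\cF_{t}]\).
\begin{enumerate}[(a)]
\item The expected number of pairs \((r,c)\) with \(\max_{t}p_{t}(r,c)\geq2/h\) is at most \(3hI\).
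\item The expected number of indices \(r\) with \(\max_{t}p_{t}(r,\xi_{r})\geq8/h\) is at most \(I\).
\end{enumerate}
\end{lemma}

\section{The Hidden Level Function}\label{sec:function}
We define \(f_{k}\) in \S\ref{sec:definition}, and the two priors used for the lower bound in \S\ref{sec:priors}.
Throughout the rest of the paper
\begin{align}
\notag
k&\geq3,
&
m&=k^{4},
&
n&=32^{k}.
\end{align}

\subsection{Labelings, Consistent Leaves, and Cells}\label{sec:definition}
Consider the complete \(k\)-ary tree of depth \(n\).
For \(j\in\{0,\ldots,n-1\}\), its \emph{level} \(j\) is the set \(\Zk^{j}\) of \emph{vertices}, and its set of \emph{leaves} is \(\Zk^{n}\).
(The elements of a protocol tree will always be called nodes and transcripts.)
The prefix of length \(j\) of a leaf \(z\) is denoted by \(z^{j}\), and the symbol following it by \(z_{j+1}\).

A \emph{labeling} assigns to each vertex a \emph{pointer} in \([m]\) and a \emph{table} in \(\Zk^{[m]}\).
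Alice holds a labeling \(a=(i_{u},s_{u})_{u}\), and Bob holds a labeling \(b=(i'_{u},s'_{u})_{u}\).
At each vertex, the pointer of one party selects an entry of the table of the other.
\begin{definition}
The \emph{consistent symbol} at the vertex \(u\) and the set of \emph{leaves consistent at level \(j\)} are
\begin{align}
\notag
\gamma(u)&=s'_{u}(i_{u})+s_{u}(i'_{u}),
&
\cS_{j}(a,b)&=\{z\in\Zk^{n}:z_{j+1}=\gamma(z^{j})\}.
\end{align}
\end{definition}
In addition, Alice and Bob hold leaf values \(F,G:\Zk^{n}\to\Zk\).
Let \(\cA\) be the set of all pairs formed by a labeling and a leaf value function.
Let \(\cM\) be the set of all matrices over \(\Ft\) whose rows and columns are indexed by \(\cA\).

For \(\ell\in\Zk\), we define \(C_{\ell}\in\cM\) as follows.
Its entry at \(((a,F),(b,G))\) is one iff there is a level \(j\) such that
\begin{align}
\label{eq:claim}
&a\text{ and }b\text{ agree at all vertices outside level }j,
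&
&\text{and}
&
F(z)+G(z)&=\ell\quad\forall z\in\cS_{j}(a,b).
\end{align}
Finally, the parties hold \emph{cells} \(U=(U_{\ell})_{\ell\in\Zk}\) and \(V=(V_{\ell})_{\ell\in\Zk}\), each cell being a member of \(\cM\).
The complete inputs are \(x=(a,F,U)\) and \(y=(b,G,V)\).
Let \(e_{xy}\in\cM\) be the matrix whose only nonzero entry is at \(((a,F),(b,G))\).
It does not depend on the cells.
\begin{definition}\label{def:function}
The \emph{hidden level function} is given by \(f_{k}(x,y)=1\) if there is an \(\ell\in\Zk\) with
\begin{align}
\label{eq:function}
U_{\ell}+V_{\ell}&=e_{xy}
&
&\text{and}
&
\langle e_{xy},C_{\ell}\rangle&=1,
\end{align}
and by \(f_{k}(x,y)=0\) otherwise.
\end{definition}
Thus the consistent leaves hold the address of a cell, and that cell holds a shared certificate.
There is no promise on the inputs.

\subsection{Two Priors}\label{sec:priors}
Let \(J\) be a uniformly random level and \(a\) an independent uniformly random labeling.
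Let \(b\) be obtained from \(a\) by replacing the labels at level \(J\) with fresh uniformly random ones.
Let \(\ell\) be uniform on \(\Zk\) and independent of \((J,a,b)\), and write \(\cS=\cS_{J}(a,b)\).
\begin{itemize}
\item Under \(\mu_{0}\), the remaining parts \(F,G,U,V\) are uniform, independent, and independent of \((J,a,b,\ell)\).
\item Under \(\mu_{1}\), the pair \((F,G)\) is uniform subject to \(F(z)+G(z)=\ell\) for all \(z\in\cS\).
Given all of these, \((U,V)\) is uniform subject to \(U_{\ell}+V_{\ell}=e_{xy}\).
\end{itemize}
Definition \ref{def:function} and the union bound give
\begin{align}
\label{eq:priors}
\mu_{1}(f_{k}=1)&=1,
&
\mu_{0}(f_{k}=1)&\leq k/|\cM|\leq1/\sqrt{k}.
\end{align}
Under \(\mu_{0}\) the level \(J\) is independent of \(x\), and it is also independent of \(y\).
Both \(\mu_{0}\) and \(\cS\) are invariant under exchanging the two parties.

\section{The Internal Information}\label{sec:internal}
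This section gives one protocol for \(f_{k}\) whose internal cost is small under every prior.
The protocol is described in \S\ref{sec:protocol}, and its error probability and cost are stated in \S\ref{sec:cost}.
The proofs are in Appendix \ref{app:internal}.

\subsection{The Protocol}\label{sec:protocol}
Fix \(\varepsilon\in(0,1/2)\) and let \(r=\lceil4\ln\frac{1}{\varepsilon}\rceil\).
A \emph{noisy copy} of a symbol is the symbol itself with probability \(1-\varepsilon/4\), and a uniformly random member of its alphabet otherwise.
Noisy copies are generated with private coins.
\begin{enumerate}[1)]
\item \emph{Screening.}
Public coins give each level one of two colors, uniformly and independently.
For each color, the parties compare the restrictions of their labelings to the levels of that color.
To do so they publicly draw \(n\) independent uniformly random Boolean functions on the set of possible restrictions.
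In round \(t\), each party sends the value of the \(t\)-th function on its own restriction.
The comparison stops at the first mismatch, or after \(n\) rounds.
If both comparisons find a mismatch, the protocol ends with output \(0\).
\item \emph{Walk.}
The parties walk from the root to a leaf \(z\).
At a vertex \(u\), Alice sends a noisy copy \(\hat{\imath}\) of \(i_{u}\) and Bob sends a noisy copy \(\hat{\imath}'\) of \(i'_{u}\).
Then Alice sends a noisy copy of \(s_{u}(\hat{\imath}')\) and Bob sends a noisy copy of \(s'_{u}(\hat{\imath})\).
The sum of the last two messages is the next symbol of \(z\).
\item \emph{Address.}
The parties exchange \(F(z)\) and \(G(z)\), and set \(\ell=F(z)+G(z)\).
\item \emph{Verification.}
In each of \(r\) trials, public coins select uniform \(v,w\in\Ft^{\cA}\), and Alice sends \(v^{\top}U_{\ell}w\) and \(v(a,F)\).
She then sends \(\langle U_{\ell},C_{\ell}\rangle\).
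Bob announces \(1\) iff \(v^{\top}(U_{\ell}+V_{\ell})w=v(a,F)\,w(b,G)\) in every trial and \(\langle U_{\ell}+V_{\ell},C_{\ell}\rangle=1\).
\end{enumerate}

\subsection{The Error Probability and the Radius}\label{sec:cost}
\begin{lemma}\label{lem:error}
The protocol computes \(f_{k}\) with error probability at most \(\varepsilon\) on every input.
\end{lemma}
At a level where the labelings agree, each party knows the distribution of the other's messages exactly.
Hence the walk costs \(O(\ln\frac{k}{\varepsilon})\) for each level at which the labelings differ, and nothing for the other levels.
Inputs that differ at \(d\) levels survive the screening with a probability that is exponentially small in \(d\).
This keeps the expected cost bounded for all inputs.
\begin{lemma}\label{lem:cost}
There are families \((Q_{y})\) and \((Q'_{x})\) such that the protocol satisfies
\begin{align}
\notag
\KL{P_{xy}}{Q_{y}}+\KL{P_{xy}}{Q'_{x}}&\leq22\ln k+14\ln\tfrac{1}{\varepsilon}+23
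&
&\forall x,y.
\end{align}
\end{lemma}
Lemmas \ref{lem:radius}, \ref{lem:error}, and \ref{lem:cost} give the first half of \eqref{eq:main}.
\begin{theorem}\label{thm:upper}
For every \(k\geq3\) and \(\varepsilon\in(0,1/2)\), \(\IC(f_{k},\varepsilon)\leq22\ln k+14\ln\frac{1}{\varepsilon}+23\).
\end{theorem}

\section{The External Information}\label{sec:external}
We now bound the external cost of an arbitrary protocol under \(\mu_{0}\).
In \S\ref{sec:leaf} we show that a protocol with a small cost does not let either party find a consistent leaf.
In \S\ref{sec:distance} we deduce that it cannot distinguish \(\mu_{0}\) from \(\mu_{1}\).
The separation and its consequence for many copies follow in \S\ref{sec:separation}.
The two lemmas of this section are proved in Appendix \ref{app:external}.

\subsection{Finding a Consistent Leaf}\label{sec:leaf}
\begin{lemma}\label{lem:leaf}
Consider a positive protocol run on inputs drawn from \(\mu_{0}\), and let \(I=\Ie_{\mu_{0}}\).
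Suppose that after the execution Alice draws a leaf \(Z\) from a distribution that depends only on \(x\) and \(\Pi\).
Then
\begin{align}
\notag
\PP[Z\in\cS]&\leq\frac{57I+5}{k}.
\end{align}
The same bound holds for a leaf drawn by Bob.
\end{lemma}
The lemma would be false if Alice knew \(J\), or if the tables had a single entry.
The following informal account shows where these two features enter.

To choose the consistent child of a vertex \(u\) at level \(J\), Alice needs the entry \(s'_{u}(i_{u})\).
Bob's table is long, so he cannot afford to disclose the right entry unless Alice has first disclosed something about \(i_{u}\).
She can do that without knowing \(J\), for instance by sending the sum of her pointers along a path.
What she cannot do is keep her choice of the child open in the meantime.
At any moment, her forecast of her own final leaf is both likely to reach a vertex and wrong about the next step at only a few levels.
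Moreover, \((A_{t})\) has only \(O(I)\) ticks.
Since she does not know \(J\), it is unlikely to be one of these few levels at any tick.
Hence each disclosed pointer comes with a guess that is already fixed, and such a guess is right with probability \(O(1/k)\).

There is one complication.
A pointer can be disclosed without any tick, because the observer may rule out the other values by what Alice does \emph{not} do.
The proof controls this possibility by using two thresholds for the posterior of the pointer.

\subsection{Distinguishing the Two Priors}\label{sec:distance}
A party can disclose information about its leaf values only on a set of leaves that it is able to point to.
By Lemma \ref{lem:leaf}, little of that information concerns \(\cS\).
Likewise, little of the information about the cells concerns the cell \(\ell\).
This leads to the following bound.
\begin{lemma}\label{lem:distance}
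For any protocol, the distributions \(P_{0}\) and \(P_{1}\) of the transcript under \(\mu_{0}\) and \(\mu_{1}\) satisfy
\begin{align}
\notag
\TV(P_{0},P_{1})&\leq\frac{12\,(\Ie_{\mu_{0}}+1)}{\sqrt{k}}.
\end{align}
\end{lemma}

\subsection{The Separation and the Direct Sum}\label{sec:separation}
\begin{theorem}\label{thm:lower}
Let \(k\geq3\) and \(\varepsilon\in(0,1/2)\).
Every protocol that computes \(f_{k}\) with error probability at most \(\varepsilon\) on every input satisfies
\begin{align}
\notag
\Ie_{\mu_{0}}&\geq\tfrac{1-2\varepsilon}{13}\sqrt{k}-1.
\end{align}
In particular, \(\ICe(f_{k},\varepsilon)\geq\frac{1-2\varepsilon}{13}\sqrt{k}-1\).
\end{theorem}
\begin{proof}[Proof of Theorem \ref{thm:lower}]
By \eqref{eq:priors}, the protocol outputs \(1\) with probability at least \(1-\varepsilon\) under \(\mu_{1}\), and with probability at most \(\varepsilon+1/\sqrt{k}\) under \(\mu_{0}\).
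Thus \(1-2\varepsilon\leq\TV(P_{0},P_{1})+1/\sqrt{k}\leq13(\Ie_{\mu_{0}}+1)/\sqrt{k}\) by Lemma \ref{lem:distance}.
\end{proof}
Theorem \ref{thm:upper} uses one protocol for all priors, and Theorem \ref{thm:lower} uses one prior for all protocols.
Hence \eqref{eq:main} is unaffected if the infimum and the maximum in \eqref{eq:priorfree} are interchanged.

Let \(\ICe(f^{N},\varepsilon)\) be the prior-free external information complexity of computing \(N\) copies of \(f\), with error probability at most \(\varepsilon\) in each coordinate on every input.
Let \(R(f^{N},\varepsilon)\) be the public-coin communication complexity of the same task, in bits.
Braverman \cite{braverman15} proved that \(\lim_{N\to\infty}R(f^{N},\varepsilon)/N=\IC(f,\varepsilon)/\ln2\) for every \(f\) and every \(\varepsilon>0\).
Since \(\ICe(f^{N},\varepsilon)\leq R(f^{N},\varepsilon)\ln2\), Theorems \ref{thm:upper} and \ref{thm:lower} have the following consequence.
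\begin{corollary}\label{cor:directsum}
For every fixed \(\varepsilon\in(0,1/2)\),
\begin{align}
\notag
\limsup\nolimits_{N\to\infty}\tfrac{1}{N}\ICe(f_{k}^{N},\varepsilon)&=O(\ln k),
&
&\text{whereas}
&
\ICe(f_{k},\varepsilon)&=\Omega(\sqrt{k}).
\end{align}
\end{corollary}

\section{Discussion}\label{sec:discussion}
The earlier separations exploit a prior under which each party can predict the other.
Requiring a small internal cost under all priors seems at first to remove this advantage, since the prior may be concentrated on inputs for which the predictions are poor.
The screening shows that the parties can protect themselves against such inputs, at a constant cost and without locating the disagreement.
No comparable protection is available against an observer.

The same screening defeats the fooling distributions of \cite{gkr16,rs18}, because a protocol can detect disagreements below the hidden level.
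This is why our lower bound has to use the order of the messages, and not only the factorization \eqref{eq:factor}.
For that reason it does not apply to the partition bound of Jain and Klauck \cite{jk10}.
We do not know whether the logarithm of the partition bound of \(f_{k}\) is large.
If it is, then the partition bound does not bound the prior-free internal information complexity from below, unlike its relaxation in \cite{kllrx15}.

We have made no attempt to shorten the inputs, whose length is triply exponential in \(k\).
It remains to be seen how large the gap can be as a function of the input length.

\appendix
\numberwithin{equation}{subsection}
\def\thesubsection{\Alph{subsection}}
\def\thesubsectiondis{\Alph{subsection}.}

\subsection{Proofs of Lemmas on Ratio Processes and Posteriors}\label{app:preliminaries}
\begin{proof}[Proof of Lemma \ref{lem:ratio}]
Let \(\psi(r)=\ln r+1/r-1\).
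This function is nonnegative, decreasing on \((0,1]\), and increasing on \([1,\infty)\).
For stopping times \(\sigma\leq\sigma'\leq T\), optional stopping gives \(\E[R_{\sigma}/R_{\sigma'}]=1\).
Hence
\begin{align}
\label{eq:psi}
\E[\psi(R_{\sigma'}/R_{\sigma})]&=\E[\ln R_{\sigma'}]-\E[\ln R_{\sigma}].
\end{align}
In particular, \(\E[\psi(R_{\sigma})]=\E[\ln R_{\sigma}]\leq\E[\ln R_{T}]\leq I\).
\begin{enumerate}[(a)]
\item
We have \(\psi\geq1/6\) outside \((1/2,2)\).
Apply \eqref{eq:psi} with \(\sigma=\min\{\rho_{r},T\}\) and \(\sigma'=\min\{\rho_{r+1},T\}\).
The left hand side is then at least \(\PP[\rho_{r+1}\leq T]/6\).
Summing over \(r\), the right hand sides telescope to \(\E[\ln R_{T}]\leq I\).
\item
If \(|\ln r|\geq k+1\), then \(\psi(r)\geq k\); for small \(r\) this follows from \(e^{k+1}\geq2(k+1)\).
Let \(\sigma\) be the first time with \(|\ln R_{t}|\geq k+1\), or \(T\) if there is none.
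The claim follows from \(\E[\psi(R_{\sigma})]\leq I\).
\item
Suppose that \(R_{s}>kR_{t}\) with \(s<t\), and choose \(r\geq0\) with \(\rho_{r}\leq s<\rho_{r+1}\).
Then \(R_{s}<2R_{\rho_{r}}\), so \(R_{\rho_{r}}/R_{t}>k/2\).
Given the past up to a finite \(\rho_{r}\), the process \((R_{\rho_{r}}/R_{t})_{t\geq\rho_{r}}\) is a nonnegative martingale starting at one.
By the maximal inequality, it exceeds \(k/2\) with probability at most \(2/k\).
By part (a), the expected number of \(r\geq0\) with a finite \(\rho_{r}\) is at most \(6I+1\).
\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:posterior}]
By \eqref{eq:factor} and the conditional independence of the inputs,
\begin{align}
\notag
\PP[x=x',y=y',\Pi_{t}=v|\Omega]&=q(v)\cdot\PP[x=x'|\Omega]A_{v}(x')\cdot\PP[y=y'|\Omega]B_{v}(y').
\end{align}
This proves part (a), because \(A\) changes only along Alice's edges and \(B\) only along Bob's.

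At a node \(v\) owned by Alice, the conditional probability of the child \(w\) given \(\cG_{t}\) is \(q(w|v)A_{w}(x)/A_{v}(x)\).
Thus \(\E[A_{t}/A_{t+1}|\cG_{t}]=\sum_{w}q(w|v)=1\).
At Bob's nodes \(A_{t+1}=A_{t}\).
Hence \((1/A_{t})\) is a martingale, and by symmetry so is \((1/B_{t})\).
Jensen's inequality then shows that \(\E[\ln A_{T}]\) and \(\E[\ln B_{T}]\) are nonnegative.
Their sum is \(I\) by \eqref{eq:factor}, so each is at most \(I\).

By \eqref{eq:posterior}, the conditional probability of the child \(w\) given \(\cF_{t}\) at Alice's node \(v\) is \(q(w|v)\) times the value of \(N_{t+1}/N_{t}\) at \(w\).
The same calculation therefore shows that \((1/N_{t})\) is a martingale for \((\cF_{t})\).
Finally, \(\E[\ln(A_{T}/N_{T})|\cF_{T}]\) is a Kullback--Leibler divergence by \eqref{eq:posterior}.
Hence \(\E[\ln N_{T}]\leq\E[\ln A_{T}]\leq I\).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:crossing}]
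Let \(\phi(r)=r\ln r-r+1\), which is convex and nonnegative.
The divergence of \(p_{T}(r,\cdot)\) from the uniform distribution is \(\frac{1}{h}\sum_{c}\phi(hp_{T}(r,c))\).
Since the \(\xi_{r}\) are conditionally independent, the expected sum of these divergences is at most
\(I((\xi_{r})_{r};\Pi|\Omega)\leq I(\Omega,x,y;\Pi)=I\).
Each \(p_{t}(r,c)\) is a martingale, so \(\phi(hp_{t}(r,c))\) is a nonnegative submartingale.
Thus, for any stopping times \(\sigma=\sigma(r,c)\),
\begin{align}
\label{eq:phi}
\E\left[\tfrac{1}{h}\sum\nolimits_{r,c}\ind{\sigma\leq T}\,\phi(hp_{\sigma}(r,c))\right]&\leq I.
\end{align}
For part (a), let \(\sigma\) be the first time with \(p_{t}(r,c)\geq2/h\), and use \(\phi\geq1/3\) on \([2,\infty)\).
For part (b), let \(\sigma\) be the first time with \(p_{t}(r,c)\geq8/h\).
Since \(\phi(r)\geq r\) on \([8,\infty)\), the left hand side of \eqref{eq:phi} is at least
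\(\E[\sum_{r,c}\ind{\sigma\leq T}p_{\sigma}(r,c)]=\E[\sum_{r,c}\ind{\sigma\leq T,\,\xi_{r}=c}]\).
\end{proof}

\subsection{Proofs of Lemmas on the Internal Information}\label{app:internal}
\begin{proof}[Proof of Lemma \ref{lem:error}]
Suppose that \(f_{k}(x,y)=1\), and let \(j\) and \(\ell\) satisfy \eqref{eq:claim} and \eqref{eq:function}.
The labelings agree on all levels whose color differs from that of \(j\), so the input survives the screening.
With probability at least \(1-\varepsilon\), the four noisy copies sent at level \(j\) are all exact.
In that case \(z\in\cS_{j}(a,b)\), the address found is \(\ell\), and every test of the verification is passed.

Suppose that \(f_{k}(x,y)=0\), and condition on the address \(\ell\) found by the protocol.
If \(U_{\ell}+V_{\ell}=e_{xy}\), then \(\langle U_{\ell}+V_{\ell},C_{\ell}\rangle=0\) and the output is \(0\).
Otherwise \(M=U_{\ell}+V_{\ell}+e_{xy}\) is nonzero, and a trial is passed iff \(v^{\top}Mw=0\).
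We have \(Mw\neq0\) with probability at least \(1/2\), and then \(v^{\top}Mw=1\) with probability \(1/2\).
So all trials are passed with probability at most \((3/4)^{r}\leq e^{-r/4}\leq\varepsilon\).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cost}]
We define \(Q_{y}\) stage by stage.
The public coins and Bob's messages are generated as in the protocol, and Alice's messages are generated as specified below.
By the chain rule, \(\KL{P_{xy}}{Q_{y}}\) is the sum of the expected conditional divergences of the stages.
Let \(d\) be the number of levels at which \(a\) and \(b\) differ.
\begin{enumerate}[(i)]
\item \emph{The screening contributes at most \(6\ln2\):}
For each comparison, \(Q_{y}\) is the equal mixture of two laws.
In the first, Alice sends the same bits as Bob.
In the second, she sends fair coin flips.
Given the public coins, the true comparison is deterministic.
If the two restrictions are equal, its transcript has probability at least \(1/2\) under \(Q_{y}\).
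If they are not, a transcript with \(t\) rounds has probability at least \(2^{-1-t}\), and the expected number of rounds is at most \(2\).
Thus each comparison contributes at most \(3\ln2\).

\item \emph{The walk contributes at most \(10\ln k+4\ln\frac{4}{\varepsilon}\):}
Under \(Q_{y}\), Alice acts as if her labeling were \(b\).
A level at which \(a\) and \(b\) agree contributes zero.
At any other level, her two messages have probabilities at least \(\frac{\varepsilon}{4m}\) and \(\frac{\varepsilon}{4k}\) under \(Q_{y}\).
Such a level therefore contributes at most \(5\ln k+2\ln\frac{4}{\varepsilon}\).

For \(d\geq1\), the walk is reached only if one color misses all \(d\) differing levels, or if a comparison of unequal restrictions finds no mismatch.
This has probability at most \(2^{1-d}+2^{1-n}\leq2^{2-d}\).
The claim follows from \(d\,2^{2-d}\leq2\).

\item \emph{The last two stages contribute at most \(\ln k+(2r+1)\ln2\):}
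Under \(Q_{y}\), Alice's messages in these stages are uniform.
\end{enumerate}
We define \(Q'_{x}\) symmetrically.
The same bounds hold for it, except that Bob sends only one bit during the verification.
Since \(r\leq4\ln\frac{1}{\varepsilon}+1\), the sum of the two divergences is at most
\begin{align}
\notag
12\ln2+22\ln k+8\ln\tfrac{4}{\varepsilon}+(2r+2)\ln2
&\leq22\ln k+(8+8\ln2)\ln\tfrac{1}{\varepsilon}+32\ln2.
\end{align}
This implies the bound in the lemma.
\end{proof}

\subsection{Proofs of Lemmas on the External Information}\label{app:external}
\begin{proof}[Proof of Lemma \ref{lem:leaf}]
By symmetry it is enough to treat Alice.
We first introduce the posteriors and Alice's forecasts.
We then bound the probabilities of seven events, and show that \(Z\in\cS\) implies one of them.

\medskip\noindent\emph{Posteriors.}
Let \(\Omega\) consist of \(J\), the common labels outside level \(J\), Alice's tables at level \(J\), and Bob's pointers at level \(J\).
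Given \(\Omega\), the input \(x\) is determined by Alice's pointers at level \(J\) together with \((F,U)\).
The input \(y\) is determined by Bob's tables at level \(J\) together with \((G,V)\).
All of these are independent and uniform, so \S\ref{sec:posterior} applies.

From now on \(u\) ranges over level \(J\), and sums over \(u\) are taken inside expectations.
Let
\begin{align}
\notag
\pi_{t}(u,i)&=\PP[i_{u}=i|\cF_{t}],
&
\beta_{t}(u,i,c)&=\PP[s'_{u}(i)=c|\cF_{t}].
\end{align}
We define three families of stopping times of \((\cF_{t})\):
\begin{itemize}
\item \(\sigma_{0}(u,i,c)\) is the first time with \(\beta_{t}(u,i,c)\geq2/k\),
\item \(\sigma_{1}(u,i)\) is the first time with \(\pi_{t}(u,i)\geq8/m\),
\item \(\sigma_{2}(u,i)\) is the first time with \(\pi_{t}(u,i)\geq k^{2}/m\).
\end{itemize}
Note that \(1\leq\sigma_{1}\leq\sigma_{2}\), because \(\pi_{0}=1/m\) and \(k\geq3\).
Lemma \ref{lem:crossing} gives
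\begin{align}
\label{eq:count0}
\E\left[\sum\nolimits_{u,i,c}\ind{\sigma_{0}(u,i,c)\leq T}\right]&\leq3kI,
\\
\label{eq:count1}
\E\left[\sum\nolimits_{u,i}\ind{\sigma_{2}(u,i)\leq T,\ i_{u}=i}\right]
\leq\E\left[\sum\nolimits_{u,i}\ind{\sigma_{1}(u,i)\leq T,\ i_{u}=i}\right]&\leq I.
\end{align}
In this proof, a tick always means a tick of \((A_{t})\).
The ticks are determined by \(x\) and the transcript.
Let \(\rho(u,i)\) be the first tick at or after \(\sigma_{1}(u,i)\); this is a stopping time of \((\cG_{t})\).

\medskip\noindent\emph{Forecasts.}
Given \(x\) and a node \(v\), consider the following \emph{solo continuation} from \(v\).
Alice follows the protocol, Bob's moves are drawn from \(q(\cdot|\cdot)\), and at the end Alice draws \(Z\) by her usual rule.
A transcript \(\tau\) below \(v\) then has probability
\begin{align}
\label{eq:solo}
\frac{q(\tau)A_{\tau}(x)}{q(v)A_{v}(x)}.
\end{align}
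For any vertex or leaf \(w\) of the \(k\)-ary tree, let \(\alpha_{t}(w)\) be the probability that \(w\) is a prefix of \(Z\) in the solo continuation from \(\Pi_{t}\).
For a vertex \(w\), let \(\hat{c}_{t}(w)\) be the symbol \(c\) maximizing \(\alpha_{t}(wc)\), with ties broken in a fixed way.
Both \(\alpha_{t}\) and \(\hat{c}_{t}\) are functions of \((x,\Pi_{t})\) alone; in particular, their definition does not involve \(J\).

Let \(\theta=e^{-2(k+1)}/k\).
Call a level \(j\) \emph{surprising at time \(t\)} if \(\alpha_{t}(Z^{j})\geq\theta\) and \(Z_{j+1}\neq\hat{c}_{t}(Z^{j})\).
The sequence \(\alpha_{t}(Z^{j})\) is nonincreasing in \(j\), it starts at one, and it drops by a factor of at least two after each surprising level.
Hence, for every \(t\),
\begin{align}
\label{eq:surprise}
\#\{j:j\text{ is surprising at time }t\}&\leq1+\log_{2}\tfrac{1}{\theta}\leq4(k+1).
\end{align}

\medskip\noindent\emph{Exceptional events.}
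Let \(u^{*}=Z^{J}\), \(i^{*}=i_{u^{*}}\), and \(c^{*}=Z_{J+1}-s_{u^{*}}(i'_{u^{*}})\).
These are determined by \((\Omega,x,Z)\), and \(Z\in\cS\) holds iff \(s'_{u^{*}}(i^{*})=c^{*}\).
\begin{enumerate}[(i)]
\item
\emph{Let \(\cE_{1}\) be the event that there are more than \(k\) ticks, or \(|\ln B_{t}|\geq k+1\) for some \(t\), or \(N_{s}>kN_{t}\) for some \(s<t\).
Then \(\PP[\cE_{1}]\leq(19I+2)/k\):}
This follows from Lemma \ref{lem:ratio}, Lemma \ref{lem:posterior}-(b), and Markov's inequality.

\item
\emph{Let \(\cE_{2}\) be the event that \(\sigma_{0}(u,i_{u},c)<\sigma_{2}(u,i_{u})\) for some \(u\) and \(c\).
Then \(\PP[\cE_{2}]\leq3I/k\):}
Fix \((u,i,c)\).
The event \(\{\sigma_{0}<\sigma_{2}\}\) is determined at time \(\sigma_{0}\).
On it, the conditional probability of \(i_{u}=i\) given \(\cF_{\sigma_{0}}\) is less than \(k^{2}/m=k^{-2}\).
Summing over \((u,i,c)\) and using \eqref{eq:count0} gives the bound.

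\item
\emph{Let \(\cE_{3}\) be the event that \(Z\in\cS\) and \(\beta_{T}(u^{*},i^{*},c^{*})<2/k\).
Then \(\PP[\cE_{3}]\leq2/k\):}
By Lemma \ref{lem:posterior}-(a), \(y\) is conditionally independent of \((x,Z)\) given \(\cF_{T}\).
Hence the conditional probability of \(Z\in\cS\) given \((\cF_{T},x,Z)\) is \(\beta_{T}(u^{*},i^{*},c^{*})\).

\item
\emph{Let \(\cE_{4}\) be the event that, for some \(u\) and \(i=i_{u}\), we have \(\sigma_{2}<\rho\) and \(N_{\sigma_{1}-1}\leq kN_{\sigma_{2}}\).
Then \(\PP[\cE_{4}]\leq32I/k\):}
Fix \((u,i)\) and condition on \(\cF_{\sigma_{2}}\), on the event that \(\sigma_{2}\leq T\) and \(N_{\sigma_{1}-1}\leq kN_{\sigma_{2}}\).
If an input \(x\) has \(\sigma_{2}<\rho\), then it has no tick in \([\sigma_{1},\sigma_{2}]\).
For such an input, both \(A_{\sigma_{1}-1}\) and \(A_{\sigma_{2}}\) are within a factor of two of the value of \(A\) at the last tick before \(\sigma_{1}\), or at time zero if there is no such tick.
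Thus \(A_{\sigma_{2}}\leq4A_{\sigma_{1}-1}\).
Using \eqref{eq:posterior} at the nodes \(\Pi_{\sigma_{2}}\) and \(\Pi_{\sigma_{1}-1}\), we get
\begin{align}
\notag
\PP[i_{u}=i,\ \sigma_{2}<\rho\,|\cF_{\sigma_{2}}]
&\leq\frac{4}{N_{\sigma_{2}}}\sum_{x':\,i_{u}=i}\PP[x=x'|\Omega]\,A_{\Pi_{\sigma_{1}-1}}(x')
=4\,\pi_{\sigma_{1}-1}(u,i)\,\frac{N_{\sigma_{1}-1}}{N_{\sigma_{2}}}
\leq\frac{32k}{m}
\leq\frac{32}{k}\,\pi_{\sigma_{2}}(u,i).
\end{align}
Since \(\E[\ind{\sigma_{2}\leq T}\pi_{\sigma_{2}}(u,i)|\Omega]=\PP[\sigma_{2}\leq T,\,i_{u}=i|\Omega]\), the bound follows from \eqref{eq:count1}.

\item
\emph{Let \(\cE_{5}\) be the event that, for some \(u\) and \(i=i_{u}\), we have \(\rho\leq\sigma_{2}\leq T\), \(\max_{c}\beta_{\sigma_{2}}(u,i,c)<2/k\), and \(\hat{c}_{\rho}(u)=\gamma(u)\).
Then \(\PP[\cE_{5}]\leq2I/k\):}
Fix \((u,i)\) and condition on \(\cF_{\sigma_{2}}\) and \(x\).
This determines whether \(i_{u}=i\), and whether the first two conditions hold.
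If they do, it also determines \(c=\hat{c}_{\rho}(u)-s_{u}(i'_{u})\), and the last condition says that \(s'_{u}(i)=c\).
By Lemma \ref{lem:posterior}-(a), this has conditional probability \(\beta_{\sigma_{2}}(u,i,c)<2/k\).
The bound follows from \eqref{eq:count1}.

\item
\emph{Let \(\cE_{6}\) be the event that \(\rho=\rho(u^{*},i^{*})\leq T\), \(\alpha_{\rho}(u^{*})<\theta\), and \(|\ln B_{t}|<k+1\) for all \(t\).
Then \(\PP[\cE_{6}]\leq I/k\):}
Fix \((u,i)\) and condition on \(\cG_{\rho}\) with \(\rho=\rho(u,i)\), on the event that \(\rho\leq T\), \(i_{u}=i\), and \(\alpha_{\rho}(u)<\theta\).
Let \(v=\Pi_{\rho}\).
By \eqref{eq:factor}, the true conditional probability of a transcript \(\tau\) below \(v\) is \eqref{eq:solo} multiplied by \(B_{\tau}(y)/B_{v}(y)\).
This factor is at most \(e^{2(k+1)}\) whenever \(|\ln B_{t}|<k+1\) for all \(t\).
Hence the conditional probability that \(u\) is a prefix of \(Z\) and \(B\) stays in this range is at most \(e^{2(k+1)}\theta=1/k\).
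Since \(\rho\leq T\) implies \(\sigma_{1}\leq T\), the bound follows from \eqref{eq:count1}.

\item
\emph{Let \(\cE_{7}\) be the event that there are at most \(k\) ticks, \(B_{T}<e^{k+1}\), and \(J\) is surprising at some tick.
Then \(\PP[\cE_{7}]\leq1/k\):}
Let \(L(x,\Pi,Z)\) be the set of levels that are surprising at some tick if there are at most \(k\) ticks, and the empty set otherwise.
By \eqref{eq:surprise}, it has at most \(4k(k+1)\) elements.
Let \(\kappa(z|x,\tau)\) be the rule by which Alice draws \(Z\).
We use \eqref{eq:factor}, bound \(B_{\tau}(y)\) by \(e^{k+1}\), and sum over \(y\).
Since \(J\) is uniform and independent of \(x\), this gives
\begin{align}
\notag
\PP[\cE_{7}]
&\leq e^{k+1}\sum_{x}\mu_{0}(x)\sum_{\tau}q(\tau)A_{\tau}(x)\sum_{z}\kappa(z|x,\tau)\,\frac{|L(x,\tau,z)|}{n}
\leq\frac{4k(k+1)e^{k+1}}{32^{k}}\leq\frac{1}{k}.
\end{align}
The second inequality holds because \eqref{eq:solo} at the root is a probability distribution.
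The third holds for all \(k\geq3\).
\end{enumerate}

\medskip\noindent\emph{Conclusion.}
Suppose that \(Z\in\cS\) and that none of the seven events occurs.
Write \(\sigma_{2}\) and \(\rho\) for the times associated with \((u^{*},i^{*})\).
\begin{itemize}
\item As \(\cE_{3}\) does not occur, \(\sigma_{0}(u^{*},i^{*},c^{*})\leq T\).
As \(\cE_{2}\) does not occur, \(\sigma_{2}\leq\sigma_{0}(u^{*},i^{*},c)\) for all \(c\).
In particular, \(\sigma_{2}\leq T\).
\item The step leading to time \(\sigma_{2}\) changes \(\pi\), so it is Alice's step and it leaves \(\beta\) unchanged.
Therefore \(\beta_{\sigma_{2}}(u^{*},i^{*},c)=\beta_{\sigma_{2}-1}(u^{*},i^{*},c)<2/k\) for all \(c\).
\item As \(\cE_{1}\) and \(\cE_{4}\) do not occur, \(\rho\leq\sigma_{2}\).
\item As \(\cE_{1}\) and \(\cE_{6}\) do not occur, \(\alpha_{\rho}(u^{*})\geq\theta\).
\item As \(\cE_{1}\) and \(\cE_{7}\) do not occur, \(J\) is not surprising at the tick \(\rho\).
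Hence \(\hat{c}_{\rho}(u^{*})=Z_{J+1}=\gamma(u^{*})\).
\end{itemize}
These statements show that \(\cE_{5}\) occurs, which is a contradiction.
Thus \(\PP[Z\in\cS]\) is at most the sum of the seven bounds, which is \((57I+5)/k\).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:distance}]
Both sides of the inequality are continuous in the transition probabilities, so we may assume that the protocol is positive.
Let \(I=\Ie_{\mu_{0}}\), and let \(\Lambda=(J,a,b,\ell)\).
The variable \(\Lambda\) has the same distribution under both priors.

Under \(\mu_{0}\) and given \((\Lambda,\Pi)\), the pairs \((F,U)\) and \((G,V)\) are independent by \eqref{eq:factor}.
Their densities with respect to the uniform distribution are
\begin{align}
\notag
g(F,U)&\propto A_{\Pi}(a,F,U),
&
h(G,V)&\propto B_{\Pi}(b,G,V).
\end{align}
Note that \(g\) depends on \((\Lambda,\Pi)\) only through \((a,\Pi)\).
We use the same letters for the marginal and conditional densities.
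For a density \(p\), let \(\Delta(p)\) be the uniform average of \((1-p)_{+}\), which is the total variation distance from the uniform distribution.
Let \(F_{\cS}\) and \(G_{\cS}\) be the restrictions of \(F\) and \(G\) to \(\cS\).
We define
\begin{align}
\notag
\delta_{A}(F)&=\Delta(g(U_{\ell}|F)),
&
\eta_{A}&=\Delta(g(F_{\cS}))+\E_{g}[\delta_{A}(F)],
\end{align}
where \(\E_{g}\) is the expectation under the density \(g\).
We define \(\delta_{B}(G)\) and \(\eta_{B}\) in the same way from \(h\).
\begin{enumerate}[(i)]
\item \emph{\(\TV(P_{0},P_{1})\leq\E_{\mu_{0}}[\eta_{A}+\eta_{B}]\):}
We use an elementary inequality.
Let \(p\) and \(p'\) be densities on the same finite set, and let \(\delta\) and \(\delta'\) be nonnegative functions on it.
Then, with \(\E\) denoting the uniform average,
\begin{align}
\label{eq:overlap}
\E[pp'(1-\delta-\delta')_{+}]&\geq1-\Delta(p)-\Delta(p')-\E[p\delta]-\E[p'\delta'].
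\end{align}
Indeed, let \(\bar{p}=\min\{p,1\}\) and \(\bar{p}'=\min\{p',1\}\).
The integrand on the left is at least \(\bar{p}\bar{p}'-p\delta-p'\delta'\), and \(\bar{p}\bar{p}'\geq1-(1-p)_{+}-(1-p')_{+}\).

Fix \(\Lambda\) and a transcript.
By \eqref{eq:factor}, the ratio of the conditional probabilities of this transcript under \(\mu_{1}\) and \(\mu_{0}\) is
\begin{align}
\notag
W&=\E_{\mu_{1}}[g(F,U)\,h(G,V)\,|\Lambda].
\end{align}
We average in three steps.

First, given \((F,G)\), the cell \(U_{\ell}\) is uniform, \(V_{\ell}\) is a fixed translate of it, and the other cells are independent and uniform.
Applying \eqref{eq:overlap} with \(\delta=\delta'=0\) to the conditional densities of these two cells, and using the nonnegativity of the average, gives
\begin{align}
\notag
W&\geq\E_{\mu_{1}}\left[g(F)\,h(G)\,(1-\delta_{A}(F)-\delta_{B}(G))_{+}\,\middle|\Lambda\right].
\end{align}
Second, given \((F_{\cS},G_{\cS})\), the remaining values of \(F\) and \(G\) are independent and uniform.
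Let \(\bar{\delta}_{A}=\E_{g}[\delta_{A}|F_{\cS}]\) and \(\bar{\delta}_{B}=\E_{h}[\delta_{B}|G_{\cS}]\).
The convexity of \((\cdot)_{+}\) gives
\begin{align}
\notag
W&\geq\E_{\mu_{1}}\left[g(F_{\cS})\,h(G_{\cS})\,(1-\bar{\delta}_{A}-\bar{\delta}_{B})_{+}\,\middle|\Lambda\right].
\end{align}
Third, \(F_{\cS}\) is uniform and \(G_{\cS}=\ell-F_{\cS}\) is a bijective image of it.
Thus \eqref{eq:overlap} gives \(W\geq1-\eta_{A}-\eta_{B}\).

The total variation distance between the two distributions of \((\Lambda,\Pi)\) is \(\E_{\mu_{0}}[(1-W)_{+}]\), and it is at least \(\TV(P_{0},P_{1})\).

\item \emph{\(\E_{\mu_{0}}[\eta_{A}]\leq6(I+1)/\sqrt{k}\):}
Fix an ordering of the leaves.
With \(H_{g}\) denoting entropies under the density \(g\), define
\begin{align}
\notag
\omega(z)&=\ln k-H_{g}\left(F(z)\,\middle|\,F(z'):z'<z\right),
&
\omega'(\ell')&=\ln|\cM|-H_{g}(U_{\ell'}|F).
\end{align}
These are nonnegative functions determined by \((a,\Pi)\).
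By the chain rule and the subadditivity of entropy, \(\sum_{z}\omega(z)+\sum_{\ell'}\omega'(\ell')\) is at most the divergence of \(g\) from the uniform distribution.
Hence
\begin{align}
\label{eq:weights}
\E_{\mu_{0}}\left[\sum\nolimits_{z}\omega(z)+\sum\nolimits_{\ell'}\omega'(\ell')\right]
&\leq I(F,U;\Pi|\Lambda)\leq I.
\end{align}
Since conditioning reduces entropy, the divergence of \(g(F_{\cS})\) from the uniform distribution is at most \(\sum_{z\in\cS}\omega(z)\).

Let \(w=\sum_{z}\omega(z)\).
Let Alice draw a leaf \(Z\) with probabilities \(\omega(z)/w\), or a fixed leaf if \(w=0\).
This rule depends only on \((a,\Pi)\), and \(\sum_{z\in\cS}\omega(z)=w\,\PP[Z\in\cS|\Lambda,\Pi]\).
Pinsker's inequality, the Cauchy--Schwarz inequality, \eqref{eq:weights}, and Lemma \ref{lem:leaf} give
\begin{align}
\notag
\E_{\mu_{0}}[\Delta(g(F_{\cS}))]
&\leq\sqrt{\tfrac{1}{2}\,\E_{\mu_{0}}[w]\;\PP[Z\in\cS]}
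\leq\sqrt{\frac{I(57I+5)}{2k}}
\leq\frac{5.4\,(I+1)}{\sqrt{k}}.
\end{align}
Under \(\mu_{0}\), the address \(\ell\) is uniform and independent of \((a,\Pi)\).
Thus Pinsker's inequality, Jensen's inequality, and \eqref{eq:weights} give
\begin{align}
\notag
\E_{\mu_{0}}\left[\E_{g}[\delta_{A}(F)]\right]
&\leq\sqrt{\tfrac{1}{2}\,\E_{\mu_{0}}[\omega'(\ell)]}
\leq\sqrt{\frac{I}{2k}}
\leq\frac{0.4\,(I+1)}{\sqrt{k}}.
\end{align}
\end{enumerate}
By symmetry, the bound in (ii) also holds for \(\eta_{B}\).
The lemma now follows from (i).
\end{proof}

\end{document}
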